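\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\title[Control beyond uniform hyperbolicity]
{Control and delocalization on surfaces beyond uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed surface of nonpositive curvature, or more generally without focal
points, every semiclassical measure either lives on flat geodesics or has full
support. On an arbitrary closed surface, the Schr\"odinger equation is
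controllable from a nonempty open set as soon as each long geodesic either spends
a definite fraction of its time there or is exponentially unstable.
\end{abstract}

\maketitle

\section{Introduction}\label{in}

Our aim is to find out how much of the geometric control condition can be dropped
when the uncontrolled geodesics are unstable, without assuming that the geodesic
flow is uniformly hyperbolic.

Let $M$ be a smooth closed connected Riemannian surface, with curvature $K$ and
geodesic flow $\phi_t$ on $S^*M$, and let $\omega\subset M$ be open and nonempty.
Exact controllability of the Schr\"odinger equation from $\omega$ in time $T$ is
equivalent to
\begin{equation}\label{obs}
\|u_0\|_{L^2(M)}^2\le C\int_0^T\|e^{it\Delta}u_0\|_{L^2(\omega)}^2\,dt .
\end{equation}
Lebeau \cite{Le} proved this for all $T>0$ when every geodesic meets $\omega$.
Burq and Zworski \cite{BZ} reduced \eqref{obs} to stationary estimates and studied
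two ways in which that condition can fail. An uncontrolled hyperbolic closed
geodesic costs a logarithm. A flat rectangle or cylinder costs nothing, provided
that everything outside it is geometrically controlled. Later, Dyatlov--Jin
\cite{DJ}, Jin \cite{Ji} and Dyatlov--Jin--Nonnenmacher \cite{DJN} showed that no
condition on $\omega$ is needed if the flow is Anosov, and that semiclassical
measures then have full support. Those results do not apply once the curvature
vanishes along a single geodesic.

We begin with three consequences of an abstract result, Theorem \ref{t:abs} below.
Call a geodesic \emph{flat} if $K$ vanishes identically along it. By a
\emph{semiclassical measure} we mean the defect measure on $S^*M$ of a sequence
$u=u_h$, $h\to0$, with
\begin{equation}\label{qm}
\|u\|=1,\qquad \|(h^2\Delta+1)u\|=o\big(h/\log(1/h)\big).
\end{equation}
This includes all quantum limits of eigenfunctions.

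\begin{thm}\label{t:1}
Suppose that $M$ has no focal points, as is the case when $K\le0$. Then every
semiclassical measure is either supported on flat geodesics or has support equal
to $S^*M$. For every $\omega$ and every $\varepsilon>0$ there is $C$ such that, for
$\lambda\ge2$ and $u\in H^2(M)$,
\begin{equation}\label{eps}
\int_M|K|\,|u|^2\le\varepsilon\|u\|^2+C\|u\|_{L^2(\omega)}^2
+C\,\frac{\log^2\lambda}{\lambda^2}\,\|(\Delta+\lambda^2)u\|^2 .
\end{equation}
\end{thm}

Thus eigenfunctions which keep some mass in the curved part of $M$ keep some mass
in every open set. Nothing is assumed about the set of flat geodesics, and
ergodicity of the flow, which is not known in this generality, is not used. To our
knowledge the closest earlier result is Rivi\`ere's entropy bound \cite{Ri}, which
allows measures with small support. Flat geodesics can carry mass: see
Donnelly \cite{Do} for quasimodes, Hassell \cite{Ha} for eigenfunctions, and
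Li--Zworski \cite{LZ} for complete concentration in the analogous billiard problem.

The second result makes no assumption on curvature.

\begin{thm}\label{t:2}
Suppose that there are $c_0,C_0>0$ and a continuous function $a\ge0$ on $S^*M$, not
identically zero and vanishing outside $S^*\omega$, such that
\begin{equation}\label{H}
\int_0^Ta(\phi_tz)\,dt+\log\|d\phi_T(z)\|\ge c_0T-C_0,\qquad z\in S^*M,\ T\ge0 .
\end{equation}
Then \eqref{obs} holds for every $T>0$, and
\begin{equation}\label{res}
\|u\|\le C\|u\|_{L^2(\omega)}+C\,\frac{\log\lambda}{\lambda}\,
\|(\Delta+\lambda^2)u\|,\qquad\lambda\ge2 .
\end{equation}
\end{thm}

Without its second term \eqref{H} is Lebeau's condition, and without its first
term it is the Anosov condition. So Theorem \ref{t:2} contains the control theorems
of \cite{Le} (for closed surfaces) and of \cite{DJN}. No pressure condition appears,
in contrast with \cite{AR}. It would not be enough to assume that the geodesics
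missing $\omega$ form a hyperbolic set. In that setting one has resolvent bounds
with a logarithmic loss, by \cite{BZ} for one orbit and by Vacossin \cite{Va} for
fractal trapped sets, and the example of Colin de Verdi\`ere--Parisse \cite{CP}
shows that the loss can occur.

Finally we combine Theorem \ref{t:1} with the flat black box of \cite{BZ}. A
\emph{flat cylinder} is an isometric immersion of $[0,b]\times\RR/l\mathbb Z$ into
$M$, and its \emph{circles} are the closed geodesics $\{x\}\times\RR/l\mathbb Z$.

\begin{thm}\label{t:3}
Suppose that $M$ has no focal points.
\begin{enumerate}
\item If $\omega$ meets every flat geodesic, then \eqref{res} holds, and
\eqref{obs} holds for every $T>0$.
\item Let finitely many flat cylinders be given. If $\omega$ meets their boundary
circles, and every flat geodesic which is not one of their circles, then
\eqref{obs} holds for large $T$.
\end{enumerate}
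\end{thm}

For instance, Donnelly's surfaces consist of a flat cylinder and a negatively
curved remainder. They are controlled from two arbitrarily small discs, one on each
boundary circle. The method of \cite{BZ} requires geometric control of the whole
remainder.

As in \cite{DJ,DJN}, we pull the control region back to holes of size close to
$\sqrt h$ and apply a fractal uncertainty principle, an idea that originates in
\cite{DZ,BD}. The rest of the argument is different. A quasimode is represented by
a stationary random pseudo-orbit, which lets us isolate its hyperbolic part. Holes
are produced only at hyperbolic times, in the spirit of \cite{Pl,Al,Bu}, and so only
at most scales, which depend on the point. The theorem of Bourgain--Dyatlov
\cite{BD} does not cover such sets, and the Appendix proves a version that does. No
regularity of stable or unstable foliations is needed. We do not treat boundaries,
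so the stadium of \cite{BZ} is not covered, and dimension two is essential.

\section{Preliminaries}\label{pr}

We write $S=\log(1/h)$. For a constant $0<\varepsilon_0\le10^{-6}$, fixed in
Sect.~\ref{ho}, we put
\[
L=h^{-\varepsilon_0},\qquad\sigma=L\sqrt h .
\]
Throughout, $h$ is small.

\subsection{The geodesic flow}
Give $S^*M$ the Sasaki metric. The differential $d\phi_t(z)$ fixes the flow
direction. On the orthogonal complement it acts by the fundamental matrix
$\MM_t(z)\in SL_2(\RR)$ of the Jacobi equation $y''+Ky=0$. Hence, for some
$\Lambda\ge1$,
\[
\|d\phi_t(z)\|=\|d\phi_t(z)^{-1}\|=\|\MM_t(z)\|\le e^{\Lambda|t|},
\]
and the second derivatives of $\phi_t$ are $O(e^{2\Lambda|t|})$. The Lyapunov
exponent of an invariant probability measure is
\[
\chi(\mu)=\lim_{t\to\infty}\frac1t\int\log\|d\phi_t\|\,d\mu
=\inf_{t>0}\frac1t\int\log\|d\phi_t\|\,d\mu .
\]
We extend $\phi_t$ to $T^*M\setminus0=S^*M\times\RR_+$ as the Hamilton flow of
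$|\xi|$, which acts trivially on the second factor. The \emph{shell} is
$\{\,||\xi|-1|\le\sigma\}$. Sets and functions on $S^*M$ are extended radially to it.

For an integer $m\ge1$ put
\[
\ell(z)=\log\|d\phi_m(z)\|\in[0,\Lambda m],\qquad
\Sigma_p^q(z)=\sum_{p\le j<q}\ell(\phi_{jm}z).
\]
The function $\ell$ is Lipschitz. A \emph{pseudo-orbit} is a sequence with
$d(z_{j+1},\phi_mz_j)\le\sigma$. If $d(z,z_0)\le\rho$, $\rho\ge\sigma$, and $j=O(S)$,
then induction gives
\begin{equation}\label{shad}
d(\phi_{jm}z,z_j)\le C(j+1)\,\rho\,\exp\sum_{0\le i<j}\ell(z_i),
\end{equation}
as long as the right side is at most $S^{-2}$. The same holds backwards in time.

\subsection{Wave packets}
We work with half-densities, refer to \cite{Zw} for the semiclassical calculus, and
put $U(t)=e^{-it\sqrt{-\Delta}}$. Choose finitely many charts, a partition of unity
$\sum\psi_k^2=1$, and $\psi\in C_c^\infty(\RR^2)$ of norm one. In the $k$th chart let
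\[
\TT u(k,x,\xi)=\frac1{2\pi h^{3/2}}\int(\psi_ku)(x')\,
\overline{\psi\big((x'-x)/\sqrt h\big)}\,e^{i\xi\cdot(x-x')/h}\,dx'.
\]
Then $\TT^*\TT=I$. For $E\subset T^*M$, $\one_E$ is multiplication by the indicator
of $E$ in every chart. The following facts are standard. The first and the third
come from non-stationary phase, since $\sigma/\sqrt h$ is a power of $1/h$. In them
$E$ lies in a fixed compact subset of $T^*M\setminus0$.
\begin{enumerate}
\item[(P1)] For fixed $t$, $\one_{E'}\TT U(t)\TT^*\one_E=O(h^\infty)$ if
$d(E',\phi_tE)\ge\sigma$.
\item[(P2)] $\TT\Op_h(b)=b\,\TT+O(h^{1/4})$ for compactly supported $b\in S_{1/4}$.
\item[(P3)] Let $\mathbf x$ be an affine function, with unit gradient, of local
canonical coordinates defined near $E$. If $I\subset\RR$ contains the
$\sigma$-neighbourhood of $\mathbf x(E)$, then
$\TT^*\one_E=\one_I(\mathbf x^w)\TT^*\one_E+O(h^\infty)$.
\end{enumerate}

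The next lemma is the usual quadratic approximation \cite{CR}. Let $(s,y)$ be Fermi
coordinates along the geodesic of $z_0\in S^*M$, with dual variables
$(\varsigma,\zeta)$. They define an immersed strip, which is enough for localized
states.

\begin{lem}\label{l:lin}
Let $0\le t_0\le S/(100\Lambda)$, and let $E$ lie within $h^{0.48}$ of $z_0$. Then
\[
U(t_0)\TT^*\one_E=\mathcal M\,\TT^*\one_E+O(h^{1/4}),
\]
where $\mathcal M$ is the tensor product of the translation by $t_0$ in $s$ and of a
metaplectic operator in $y$ which quantizes $\MM_{t_0}(z_0)$.
\end{lem}

\begin{proof}
Within distance $R$ of $\phi_tz_0$ we have
$|\xi|=\varsigma+\frac12(\zeta^2+K(\phi_tz_0)y^2)+O(R^3)$, uniformly in $t$, and the
subprincipal symbol of $\sqrt{-\Delta}$ vanishes. The quadratic Hamiltonian generates
$\mathcal M$. Its evolution of $\TT^*\one_EF$ stays microlocalized within
$R=Ch^{0.47}$ of $\phi_tz_0$, because $e^{\Lambda t_0}\le h^{-0.01}$. By Duhamel's
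formula the error is $O(t_0R^3/h)$.
\end{proof}

\section{From quasimodes to random pseudo-orbits}\label{ra}

Let $u$ satisfy \eqref{qm} and have semiclassical measure $\mu$. We project $u$ onto
the spectral subspace $|h\sqrt{-\Delta}-1|\le h$ and normalize. This preserves
\eqref{qm} and $\mu$, and makes $\TT u$ negligible outside the shell. By \eqref{qm},
\begin{equation}\label{inv}
\|U(t)u-e^{-it/h}u\|=o(|t|/S).
\end{equation}
Let $\mu_h$ be the radial projection to $S^*M$ of the probability measure $|\TT u|^2$.
By (P2), $\mu_h\to\mu$ weakly.

\begin{prop}\label{p:chain}
For each $m$ there is a stationary process $(z_j)_{j\in\mathbb Z}$ on $S^*M$ such that
$z_0$ has law $\mu_h$ and
\[
\mathbb P\big(d(z_1,\phi_mz_0)>\sigma\big)=o(1/S).
\]
\end{prop}

\begin{proof}
Let $E\subset S^*M$ be closed, and let $E'$ be the closed $\sigma$-neighbourhood of
$\phi_mE$. By \eqref{inv} and (P1),
\[
\|\one_E\TT u\|=\|\one_E\TT U(-m)\TT^*\one_{E'}\TT u\|+o(1/S)
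\le\|\one_{E'}\TT u\|+o(1/S).
\]
Hence $\mu_h(E)\le\mu_h(E')+o(1/S)$, uniformly in $E$. Strassen's theorem
\cite[Theorem 11.6.2]{Du} says that this is equivalent to the existence of a pair
$(z_0,z_1)$, with both marginals equal to $\mu_h$, satisfying the stated bound. Take
the stationary Markov chain with this two-step law.
\end{proof}

With probability $1-o(1)$ the process is therefore a pseudo-orbit for $O(S)$ steps.
It may spend most of its time in regions with no hyperbolicity. The next lemma shows
that this does not matter if we weight by the expansion rate.

\begin{lem}\label{l:wt}
Let $w_j\ge0$ be stationary and bounded, $c>0$ and $q\ge1$. Then
\[
\EE\big[w_0\,;\ w_0+\dots+w_{q-1}\le cq\big]\le c,
\]
and likewise with $w_{1-q}+\dots+w_0$.
\end{lem}

\begin{proof}
Consider the indices $0\le i<q$ with $w_i+\dots+w_{i+q-1}\le cq$. They all lie in the
window that starts at the first of them, so their weights add up to at most $cq$.
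Take expectations and divide by $q$.
\end{proof}

\section{Hyperbolic times and holes}\label{ho}

Let $a\ge0$ be continuous on $S^*M$, and let
\[
\Gamma_a=\{z:\ a(\phi_tz)=0\text{ for all }t\in\RR\}.
\]
An \emph{unstable arc} is a regular $C^1$ curve whose length under $\phi_{-t}$ tends
to zero exponentially as $t\to+\infty$. Stable arcs are defined by reversing time. We
make two assumptions, both symmetric under time reversal.
\begin{enumerate}
\item[(A1)] For every $\varepsilon>0$ there are $m$ and $\alpha_1>0$ such that, for all
$z$ and $N$,
\[
\int_0^{Nm}a(\phi_tz)\,dt\le\alpha_1Nm\quad\Longrightarrow\quad
\log\|d\phi_{Nm}(z)\|\ge\Sigma_0^N(z)-\varepsilon Nm .
\]
\item[(A2)] $\Gamma_a$ contains no stable or unstable arc.
\end{enumerate}
The first says that expansion, once gained, is not cancelled on orbits which rarely
see $a$. It excludes the neutral blocks of \cite{BCS}, and it is what fails in
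\cite{CP}. It gives no lower bound on expansion.

\begin{thm}\label{t:abs}
Assume {\rm(A1)} and {\rm(A2)}. If $\mu$ is a semiclassical measure with
$\int a\,d\mu=0$, then $\chi(\mu)=0$.
\end{thm}

We argue by contradiction and suppose that $\chi=\chi(\mu)>0$. Put
\[
c=\frac{\chi}{100},\qquad\varepsilon_0=\frac{c}{10^4\Lambda},\qquad
C_1=\frac2c,\qquad\eta=\frac{\varepsilon_0}{10^4}.
\]
Let $m$ be given by (A1) with $\varepsilon=\eta/(4C_1)$, and put
\[
n=\Big\lfloor\frac{S}{100\Lambda m}\Big\rfloor,\qquad t_0=nm,\qquad
s_*=\frac S2-6\log L .
\]
A small constant $\alpha>0$ will be chosen last. Let $N(z)\le\infty$ be the first $N$
with $\Sigma_0^N(z)\ge s_*$. We call $z$ \emph{good} if
\begin{equation}\label{good}
mN(z)\le C_1S,\qquad\int_{-t_0}^{mN(z)}a(\phi_tz)\,dt\le\alpha S,\qquad
\Sigma_{-n}^0(z)\ge50\log L .
\end{equation}
For small $\alpha$ and good $z$, (A1) gives
\begin{equation}\label{add}
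\log\|d\phi_{t_0+jm}(\phi_{-t_0}z)\|\ge\Sigma_{-n}^j(z)-\tfrac12\eta S,
\qquad 0\le j\le N(z).
\end{equation}

\begin{prop}\label{p:holes}
There are $\nu,C_2>0$, independent of $\alpha$ and $h$, with the following property.
For every unit speed geodesic $W:\RR\to S^*M$ of the Sasaki metric there are sets
$H(r)\subset\RR$, $r>0$, such that if $z=W(\theta)$ is good and
\begin{equation}\label{dir}
\log|d\phi_{mN}(z)W'(\theta)|\ge\Sigma_0^N(z)-\eta S,\qquad N=N(z),
\end{equation}
then, as $r$ runs through any geometric progression of ratio $2$ in
$[L^7\sqrt h,h^{1/4}]$,
\begin{enumerate}
\item $H(r)\cap[\theta-r,\theta+r]$ contains an interval of length $\nu r$ for all but
$5\eta S$ values of $r$;
\item $\theta\in H(r)$ for at most $C_2\alpha S$ values of $r$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $g_j(\theta)=\log|\partial_\theta\phi_{jm}W(\theta)|$ and $c'=\eta/C_1$. We drop
the arguments $\theta$ and $z$ when possible. Since
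$g_{j+1}-g_j\le\ell(\phi_{jm}z)$, the difference $\Sigma_0^j-g_j$ is nondecreasing. By
\eqref{dir} it lies in $[0,\eta S]$ for $j\le N$.

\emph{Step 1: most scales come from hyperbolic times.} Put
$y_j=2g_j-\Sigma_0^j-c'mj$, and call $p\le N$ \emph{hyperbolic} if $y_p\ge y_j$ for all
$j\le p$. For such $p$,
\begin{equation}\label{hyp}
2(g_p-g_j)\ge\Sigma_j^p+c'(p-j),\qquad\text{hence}\qquad g_p-g_j\ge c'(p-j).
\end{equation}
If $p'<p$ are consecutive hyperbolic times, then
\[
y_p-y_{p'}\le g_p-g_{p'},\qquad y_p-y_{p'}\le y_p-y_{p-1}\le\Lambda m .
\]
So the intervals $(g_p-(y_p-y_{p'}),\,g_p]$ are disjoint, have length at most
$\Lambda m$, and lie in $[0,s_*+\Lambda m]$. Their total length is
$\max y_j\ge y_N\ge s_*-3\eta S$. Consequently, for all but $5\eta S$ values of
$r=e^{-s}$ in the progression, there is a hyperbolic time $p$ with
\begin{equation}\label{near}
|g_p-s|\le\Lambda m+1 .
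\end{equation}

\emph{Step 2: distortion.} Let $p$ be hyperbolic, and put
\[
\gamma_j(\tau)=\phi_{jm}W(\theta+e^{-g_p}\tau),\qquad
v_j=|\gamma_j'(0)|=e^{g_j-g_p}\le e^{-c'(p-j)} .
\]
We claim that there are constants $A$ and $\delta\le e^{-\Lambda m-1}$ such that
\begin{equation}\label{dist}
\tfrac12v_j\le|\gamma_j'(\tau)|\le2v_j,\qquad|\nabla_\tau\gamma_j'(\tau)|\le Av_j,
\qquad|\tau|\le\delta,\ j\le p .
\end{equation}
Indeed, suppose that $|\gamma_i'|\le2v_i$ for $i<j$. Then
\[
|\nabla_\tau\gamma_{i+1}'|\le e^{\ell(\phi_{im}z)}(1+Cv_i)|\nabla_\tau\gamma_i'|+Cv_i^2,
\]
with $\nabla_\tau\gamma_0'=0$ and $\sum v_i\le C$. By \eqref{hyp},
\[
|\nabla_\tau\gamma_j'|\le C\sum_{i<j}e^{\Sigma_i^j}v_i^2
\le Ce^{-\Sigma_j^p}\sum_{i<j}e^{-c'(p-i)}\le Av_j .
\]
If $2A\delta\le1$, this gives the first part of \eqref{dist} at step $j$, and the
induction closes.

\emph{Step 3: macroscopic holes.} There are $k$ and $\nu_0>0$ with the following
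property. If $\gamma:[-\delta,\delta]\to S^*M$ satisfies
\[
\tfrac12\le|\gamma'|\le2,\qquad|\nabla_\tau\gamma'|\le A,\qquad
|(\phi_{-jm}\gamma)'|\le2e^{-c'j}\quad(0\le j\le k),
\]
then $a(\phi_t\gamma(\tau))>2\nu_0$ for some $\tau$ and some $|t|\le km$. Otherwise let
$k\to\infty$ and $\nu_0\to0$. A $C^1$ limit of counterexamples is an unstable arc in
$\Gamma_a$, contrary to (A2). By uniform continuity, $a(\phi_t\gamma)>\nu_0$ on an
interval of $\tau$ whose length is bounded below.

\emph{Step 4: the sets $H(r)$.} Let $H(e^{-s})$ consist of the $\theta'$ for which there
are $p\ge0$ and $t$ with
\begin{gather*}
p+k\le N(W(\theta')),\qquad|g_p(\theta')-s|\le\Lambda m+2,\\
|t-pm|\le km,\qquad a(\phi_tW(\theta'))>\nu_0 .
\end{gather*}
Let $r=e^{-s}$ be in the progression, so that $S/4\le s\le s_*-\log L$, and let $p$ be
hyperbolic and satisfy \eqref{near}. Then $p\ge k$, and Step 3 applies to $\gamma_p$.
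For $|\theta'-\theta|\le\delta e^{-g_p}$, \eqref{dist} gives
$|g_p(\theta')-g_p(\theta)|\le1$ and
\[
\Sigma_0^p(W(\theta'))\le\Sigma_0^p(z)+C\le s_*-\tfrac12\log L .
\]
In particular $p+k\le N(W(\theta'))$. Since $\delta e^{-g_p}\le r$, this proves (1).

For (2), the second condition in \eqref{good} and the uniform continuity of $a$ show
that at most $C\alpha S$ integers $p\le N-k$ have $a(\phi_tz)>\nu_0$ for some
$|t-pm|\le km$. Each of them accounts for a bounded number of values of $r$.
\end{proof}

\section{Semiclassical estimates}\label{se}

Let $X$ be the set of $z\in S^*M$ such that $\phi_\tau z'$ is good whenever
\[
d(z',z)\le L^5\sqrt h,\qquad|\tau|\le h^{1/4}.
\]
Let $Y$ be defined in the same way for the reversed flow. Both sets are extended to
the shell.

\begin{prop}\label{p:fup}
If $\alpha$ is small enough, there is $\beta>0$ such that
\[
\|\one_X\TT U(t_0)\TT^*\one_Y\|\le h^\beta .
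\]
\end{prop}

\begin{proof}
\emph{Step 1: localization.} Split $Y$ into the boundedly many sets $Y_q$ on which
$q\log L\le\Sigma_0^n<(q+1)\log L$. By \eqref{good}, $q\ge50$. Fix $q$ and put
$R=\sigma L^{q+2}\le h^{0.485}$. Partition the shell into cells of diameter at most
$R$, so that each ball of radius $R$ meets a bounded number of them. For two cells
$B,B'$ put
\[
E=Y_q\cap B\cap\phi_{-t_0}(B'),\qquad E'=X\cap B'^*\cap\phi_{t_0}(B^*),
\]
where a star denotes the $R$-neighbourhood. The sets $E$ are disjoint, and the sets
$E'$ have bounded overlap.

Iterating (P1), we see that $\TT U(t_0)\TT^*\one_E$ is negligible outside the set of
endpoints of $n$-step pseudo-orbits starting in $E$. By \eqref{shad}, used in both
time directions, these endpoints lie in $B'^*\cap\phi_{t_0}(B^*)$. Hence
\[
\one_X\TT U(t_0)\TT^*\one_E=\one_{E'}\TT U(t_0)\TT^*\one_E+O(h^\infty).
\]
There are polynomially many cells. By the Cauchy--Schwarz inequality it suffices to
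bound $\one_{E'}\TT U(t_0)\TT^*\one_E$ uniformly by a power of $h$.

\emph{Step 2: reduction to one dimension.} Take $z_0\in S^*M$ to be the projection of a
point of $E$, and put $\MM=\MM_{t_0}(z_0)$, $J=\|\MM\|$. By \eqref{add} for the reversed
flow,
\[
L^{q-1}\le J\le h^{-1/100}.
\]
Let $e_-$ be a unit vector most contracted by $\MM$, and $e_+$ a unit vector most
contracted by $\MM^{-1}$. Let $W_-$ and $W_+$ be the Sasaki geodesics through $z_0$ and
$\phi_{t_0}z_0$ with these initial vectors.

We use the Fermi coordinates of Lemma \ref{l:lin} and write $v=(y,\zeta)$. On balls of
radius $CR$ the maps $\phi_{\pm t_0}$ are affine up to $O(R^2h^{-1/50})=O(h^{0.95})$. So
on $E'$ we have $|v|+|\MM^{-1}v|\le CR$, and $v$ lies within $CR/J\le CL^4\sqrt h$ of the
line $\RR e_+$. The other two coordinates are removed by the radial projection and by
flowing for a time $O(R)$, which changes $v$ by $O(R^2)$. By the definition of $X$, the
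set
\[
X'=\{\theta:\ |\theta|\le CR,\ W_+(\theta)\text{ is good}\}
\]
therefore contains the $\sigma$-neighbourhood of $\mathbf x_+(E')$, where
$\mathbf x_+=\langle v,e_+\rangle$. Define $Y'$ and $\mathbf x_-=\langle v,e_-\rangle$
in the same way from $W_-$ and the reversed flow. By (P3) and Lemma \ref{l:lin},
\begin{equation}\label{red}
\|\one_{E'}\TT U(t_0)\TT^*\one_E\|\le
\|\one_{X'}(\mathcal M^*\mathbf x_+^w\mathcal M)\,\one_{Y'}(\mathbf x_-^w)\|+O(h^{1/4}).
\end{equation}
The two operators in parentheses are the quantizations of the linear forms
$\langle\MM v,e_+\rangle$ and $\langle v,e_-\rangle$. Their commutator is $\pm ihJ$.

\emph{Step 3: the points of $X'$ satisfy \eqref{dir}.} Let $z=W_+(\theta)$,
$\theta\in X'$, and $N=N(z)$. The point $\phi_{-t_0}z$ is within $h^{0.47}$ of $z_0$. So
$d\phi_{t_0}(\phi_{-t_0}z)$ differs from $d\phi_{t_0}(z_0)$ by $o(1)$, and it maps the unit
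ball into an $O(1)$-neighbourhood of the segment $[-J,J]\,W_+'(\theta)$. Also
$J\le Ce^{\Sigma_{-n}^0(z)}$. Together with \eqref{add} this gives
\[
e^{\Sigma_{-n}^0+\Sigma_0^N-\eta S/2}\le
Ce^{\Sigma_{-n}^0}\,|d\phi_{mN}(z)W_+'(\theta)|+Ce^{\Sigma_0^N}.
\]
The last term is negligible because $\Sigma_{-n}^0\ge50\log L>\eta S$, and \eqref{dir}
follows. The same argument applies to $Y'$.

\emph{Step 4: the uncertainty principle.} By the Stone--von Neumann theorem, the two
operators in \eqref{red} are unitarily equivalent to copies of
\[
L^8\sqrt h\;x\qquad\text{and}\qquad\pm JL^{-8}\sqrt h\;D_x
\]
on $L^2(\RR)$. Put $n_0=\lfloor\log_2L\rfloor$. For $1\le i\le n_0$, the scales $2^{-i}$ in
$x$ and $2^i$ in $D_x$ correspond to
\[
r=2^{-i}L^8\sqrt h\quad\text{on }W_+,\qquad r=2^iJL^{-8}\sqrt h\quad\text{on }W_- .
\]
All of these lie in $[L^7\sqrt h,h^{1/4}]$, and $5\eta S\le n_0/100$. Let $\alpha_0$ be the
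constant of Theorem A for the $\nu$ of Proposition \ref{p:holes}, and choose $\alpha$ so
that $C_2\alpha S\le\alpha_0n_0$. That proposition then verifies the hypotheses of
Theorem A. The norm on the right of \eqref{red} is thus at most $Ce^{-\beta_0n_0}$, a
positive power of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:abs}]
Let $(z_j)$ be the process of Proposition \ref{p:chain}, and put $w=\ell/m$,
$w_j=w(z_j)$. Then
\begin{equation}\label{Ew}
\EE w_0\to\int w\,d\mu\ge\chi=100c .
\end{equation}
Let $q=\lfloor C_1S/m\rfloor$. With probability $1-o(1)$, the process is a pseudo-orbit
for $|j|\le n+q$, and
\[
\sum_{|j|\le n+q}\int_0^ma(\phi_tz_j)\,dt\le\tfrac12\alpha S .
\]
Indeed, this sum has expectation $o(S)$, since $\mu$ is invariant and $\int a\,d\mu=0$.
By Lemma \ref{l:wt}, outside an event on which the integral of $w_0$ is at most $3c$, we
also have
\[
\sum_{0\le j<n}\ell(z_j)>ct_0,\qquad\sum_{0\le j<q}\ell(z_j)>cqm,\qquad
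\sum_{-q<j\le0}\ell(z_j)>cqm .
\]
Here $ct_0=100\log L+O(1)$ and $cqm=2S+O(1)$, while the first sum is at most $S/100$.

Let $\Omega$ be the event that all these statements hold. On $\Omega$ we have $z_n\in X$
and $z_0\in Y$. To see this, let $d(z',z_n)\le L^5\sqrt h$. By \eqref{shad}, the orbit of
$z'$ follows the process within $O(S/L)$, backwards for $n$ steps, and forwards until
the sum of the $\ell(z_j)$ exceeds $s_*+1$. That takes fewer than $q$ steps. The sums
and the integral in \eqref{good} are then within $o(1)$ and $o(S)$ of those along the
process, and a time shift by at most $h^{1/4}$ does not affect this. The case of $z_0$
is symmetric. On $\Omega$ we also have $d(\phi_{-t_0}z_n,z_0)=o(1)$.

Choose a smooth real $b$, compactly supported in $T^*M\setminus0$, with $|b^2-w|\le c$ on
$S^*M$, and put $f=\Op_h(b)u$. By Egorov's theorem for logarithmic times
\cite[Sect.~11.4]{Zw} and \eqref{inv},
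\[
U(t_0)f=e^{-it_0/h}\Op_h(b\circ\phi_{-t_0})u+o(1),\qquad b\circ\phi_{-t_0}\in S_{1/4}.
\]
Hence (P2) gives
\begin{align*}
\|\one_X\TT U(t_0)f\|^2&=\EE\big[b^2(\phi_{-t_0}z_n);\,z_n\in X\big]+o(1)
\ge\EE w_0-4c-o(1),\\
\|\one_Y\TT f\|^2&=\EE\big[b^2(z_0);\,z_0\in Y\big]+o(1)\ge\EE w_0-4c-o(1),
\end{align*}
and $\|f\|^2\le\EE w_0+c+o(1)$. Any two contractions satisfy
\[
\|A_1f\|^2+\|A_2f\|^2\le(1+\|A_1A_2^*\|)\,\|f\|^2 .
\]
Take $A_1=\one_X\TT U(t_0)$ and $A_2=\one_Y\TT$. Proposition \ref{p:fup} then gives
$\EE w_0\le9c+o(1)$, contradicting \eqref{Ew}.
\end{proof}

\section{Examples and applications}\label{ex}

We use two standard reductions. First, \eqref{eps} and \eqref{res} are proved by
contradiction. A normalized sequence violating one of them has
$\|u\|_{L^2(\omega)}\to0$. It also has $\lambda\to\infty$, by unique continuation, and it
satisfies \eqref{qm} with $h=1/\lambda$. So it produces a semiclassical measure with
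$\mu(S^*\omega)=0$, and hence with no mass on any geodesic meeting $\omega$. Second, an
estimate
\begin{equation}\label{hau}
\|u\|\le G(\lambda)\|(\Delta+\lambda^2)u\|+C\|u\|_{L^2(\omega)},\qquad\lambda\ge2,
\end{equation}
implies \eqref{obs} for large $T$ if $G$ is bounded, and for all $T>0$ if
$G(\lambda)\to0$. See \cite[Theorem 7]{BZ} and \cite{Mi}.

\subsection{Surfaces without focal points}
We may assume that $M$ is not flat, since otherwise Theorem \ref{t:1} is trivial. We
use three classical facts.
\begin{itemize}
\item Along each geodesic, Green's unstable solution $y_u$ of the Jacobi equation is
positive and nondecreasing. The quotient $y_u'/y_u$ defines a bounded measurable
function $r\ge0$ on $S^*M$ \cite{Eb}.
\item Two geodesics of the universal cover which stay at bounded distance bound a flat
strip \cite{OS}.
\item $M$ also carries a hyperbolic metric \cite{Ho}. Each geodesic of the universal
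cover stays at uniformly bounded distance from a hyperbolic geodesic \cite{Mo}. So it
has two endpoints on the circle at infinity, and they depend continuously on its
initial vector.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:1}]
Normalize $y_u(0)=1$, so that $y_u(t)=\exp\int_0^tr(\phi_sz)\,ds$. A second solution is
$y_u(t)\int_0^ty_u^{-2}\le t\,y_u(t)$. Hence
\begin{equation}\label{jac}
C^{-1}y_u(t)\le\|d\phi_t(z)\|\le C(1+t)\,y_u(t),\qquad t\ge0 .
\end{equation}
It follows that $\Sigma_0^N\le\log\|d\phi_{Nm}\|+N\log(C(1+m))+C$. So (A1) holds for
every $a$. It also follows that $\chi(\mu)=\int r\,d\mu$. If this vanishes, then $r=0$
along $\mu$-almost every geodesic, and the Riccati equation $r'+r^2+K=0$ shows that
$\mu$ is supported on flat geodesics.

Next we check (A2) for every $a\not\equiv0$. Suppose that $\Gamma_a$ contains an unstable
arc, and lift it to the universal cover. Its geodesics have a common backward endpoint
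$p$. Their forward endpoints are distinct, since two geodesics which converge in the
past cannot bound a flat strip. So these endpoints fill an interval. Choose $p'$ in
this interval such that the hyperbolic geodesic from $p$ to $p'$ projects to a dense
orbit, and let $\gamma$ be the geodesic of the arc ending at $p'$.

Let $\gamma_0$ be any non-flat geodesic. There are deck transformations under which
$(p,p')$ converges to the pair of endpoints of $\gamma_0$. The corresponding translates
of $\gamma$ meet a fixed compact set, so a subsequence converges to a geodesic with the
same endpoints as $\gamma_0$. By the flat strip theorem the limit is $\gamma_0$. Thus
$\Gamma_a$ contains all non-flat geodesics.

These are dense. Indeed, an open set of flat geodesics would contain a fan of rays
sweeping out a flat sector. The sector would contain discs of radius larger than the
diameter of $M$, and $M$ would be flat. So $a\equiv0$, a contradiction. Stable arcs are
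excluded in the same way.

If $\mu$ does not have full support, choose $a\not\equiv0$ vanishing on its support.
Theorem \ref{t:abs} gives $\chi(\mu)=0$, which proves the dichotomy. A sequence violating
\eqref{eps} would give a measure with $\mu(S^*\omega)=0$ and
$\int|K|\,d\mu\ge\varepsilon$, and the dichotomy excludes this.
\end{proof}

\subsection{Geometric control combined with instability}

\begin{proof}[Proof of Theorem \ref{t:2}]
Integrating \eqref{H} shows that $\chi(\mu)\ge c_0$ for every invariant $\mu$ with
$\int a\,d\mu=0$. By Theorem \ref{t:abs} and the two reductions above, it suffices to
check (A1) and (A2).

\emph{Proof of {\rm(A1)}.} Fix an orbit segment of length $T=Nm$, and write $\MM_{s,t}$ for
the Jacobi matrix from time $s$ to time $t$. Call an integer $t\in[0,T]$ \emph{calm} if
$\int_Ia\le\frac12c_0|I|+1$ for every interval $I\subset[0,T]$ containing $t$. The other
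integers can be covered by intervals which violate this inequality and overlap at most
twice. So there are at most $C\int_0^Ta$ of them. We claim that for calm $t$ and
$0\le t_-\le t\le t_+\le T$,
\begin{equation}\label{calm}
g:=\log\|\MM_{t_-,t}\|+\log\|\MM_{t,t_+}\|-\log\|\MM_{t_-,t_+}\|\le C_3,
\end{equation}
where $C_3$ depends only on $c_0$, $C_0$ and $\Lambda$.

Consider the path $x_s=\MM_{t,s}^{-1}\cdot i$ in the hyperbolic plane. It satisfies
$d(x_s,x_{s'})=2\log\|\MM_{s,s'}\|$, so its speed is at most $2\Lambda$. By \eqref{H},
\begin{equation}\label{qg}
d(x_s,x_{s'})\ge c_0(s'-s)-C\qquad\text{for }s\le t\le s'.
\end{equation}
Suppose that $g\ge1$. The points $x_{t_\pm}$ are at distance at least $g$ from $x_t$, and by
the law of cosines they subtend an angle $O(e^{-g})$ there. Let $s_\pm$ be the time between
$t$ and $t_\pm$, closest to $t_\pm$, at which $d(x_t,x_s)=g$. Between $s_\pm$ and $t_\pm$, the
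angular speed of the path as seen from $x_t$ is at most $C\min(e^{-g},e^{-c_0|s-t|})$.
Hence $x_{s_-}$ and $x_{s_+}$ subtend an angle $O(ge^{-g})$, and
$d(x_{s_-},x_{s_+})\le2\log g+C$. On the other hand $s_+-s_-\ge g/\Lambda$. By \eqref{qg},
$g$ is bounded, which proves \eqref{calm}.

Apply \eqref{calm} with $t_-=0$, $t=jm$ and $t_+=(j+1)m$. When $jm$ is not calm, use the
trivial bound $g\le2\Lambda m$. Summing over $j$,
\[
\Sigma_0^N-\log\|d\phi_{Nm}\|\le C_3N+C\Lambda m\int_0^Ta .
\]
Take $m$ large and then $\alpha_1$ small.

\emph{Proof of {\rm(A2)}.} On $\Gamma_a$ the norm of the $SL_2(\RR)$ cocycle $\MM_t$ grows
exponentially and uniformly. So $\Gamma_a$ is a hyperbolic set \cite{Yo}. Let $Z$ be the set
of its points whose strong unstable manifolds lie in $\Gamma_a$. It is closed and invariant,
and it contains the unstable manifolds of its points. If $\Gamma_a$ contains an unstable
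arc, then $Z$ is nonempty, because it contains the forward limit points of any interior
point of the arc. The local stable manifolds of the points of $Z$ then fill a
neighbourhood of $Z$. Recurrent points of that neighbourhood belong to $Z$, and they are
dense since the flow preserves volume. So $Z$ is open, $Z=S^*M$, and $a\equiv0$, a
contradiction. Stable arcs are treated by reversing time.
\end{proof}

\subsection{Flat cylinders as black boxes}

\begin{proof}[Proof of Theorem \ref{t:3}]
By Theorem \ref{t:1}, a semiclassical measure with $\mu(S^*\omega)=0$ is carried by the flat
geodesics which miss $\omega$. In case (1) there are none, so \eqref{res} holds.

In case (2) we prove \eqref{hau} with $G$ constant. If it fails, there is a normalized
sequence with $(\Delta+\lambda^2)u\to0$ whose measure $\mu$ is carried by circles of the
given cylinders and vanishes near their boundary circles. Pull $u$ back to one cylinder,
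with coordinates $(x,y)$, and let $d(x)=\min(x,b-x)$. For some $\delta>0$ the pulled back
measure vanishes where $d(x)<2\delta$ and $|\xi_y|>1-2\delta$. Choose $\psi$ equal to $1$ near
$\pm1$ and supported in $|\xi_y|>1-\delta$, and put $v=\psi(hD_y)u$. Then $v\to0$ in
$L^2(\{\delta/2<d<\delta\})$. Let $\kappa(x)$ equal $0$ for $d\le\delta/2$ and $1$ for
$d\ge\delta$. Then
\[
(\Delta+\lambda^2)(\kappa v)=\kappa\psi(hD_y)(\Delta+\lambda^2)u
+2\partial_x(\kappa'v)-\kappa''v\longrightarrow0\quad\text{in }H^{-1}_xL^2_y .
\]
By \cite[Proposition 6.1]{BZ}, which holds for cylinders as well as rectangles, functions
$f$ vanishing at $x=0,b$ satisfy
\[
\|f\|\le C\|(\Delta+\lambda^2)f\|_{H^{-1}_xL^2_y}+C\|f\|_{L^2(\{\delta/2<x<\delta\})},
\]
uniformly in $\lambda$. Hence $\kappa v\to0$, and $\mu$ gives no mass to the circles of this
cylinder. So $\mu=0$, which is impossible.
\end{proof}

\begin{rem}
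The condition in Theorem \ref{t:3}(1) is essentially necessary for \eqref{res}. By
\cite[Theorem 4]{BZ}, \eqref{res} implies that states of frequency $1/h$ are observed within
semiclassical time $C\log(1/h)$. Along a flat geodesic the linearized flow grows only
linearly, and a coherent state follows it for a power of $1/h$ \cite{CR}. So \eqref{res}
fails if some flat geodesic stays at positive distance from $\omega$.
\end{rem}

\section*{Appendix}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{prop}{0}
\renewcommand{\thesection}{\Alph{section}}

We prove the uncertainty principle used in Proposition \ref{p:fup}. Let
$H_i,H_i'\subset\RR$, $1\le i\le n$, and $0<\nu<1$. We say that $x$ is \emph{exposed at $i$}
if $H_i\cap[x-2^{-i},x+2^{-i}]$ contains an interval of length $\nu2^{-i}$. We say that $\xi$
is exposed at $i$ if $H_i'\cap[\xi-2^i,\xi+2^i]$ contains an interval of length $\nu2^i$.

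\begin{thmA}
There are $\alpha_0,\beta_0,C>0$, depending only on $\nu$, with the following property.
Suppose that each $x\in X$ is exposed for at least $0.99n$ values of $i$, and lies in $H_i$
for at most $\alpha_0n$ values. Suppose the same for each $\xi\in Y$ and the sets $H_i'$. Then
\[
\|\one_X(x)\one_Y(D)\|_{L^2(\RR)\to L^2(\RR)}\le Ce^{-\beta_0n}.
\]
\end{thmA}

For porous sets this is the theorem of \cite{BD}, and we follow that paper in iterating a
unique continuation estimate over scales. In place of the Beurling--Malliavin theorem we
use Beurling's gap theorem \cite[Ch.~VII.A]{Ko}. It states that a Schwartz function is zero
if it vanishes on an interval and its Fourier transform vanishes on disjoint intervals
$(a_l,b_l)\subset(0,\infty)$, $a_l\to\infty$, with $\sum((b_l-a_l)/a_l)^2=\infty$.

Let $\varphi=\pi^{-1/4}e^{-x^2/2}$, and fix $R\ge1$ with $\int_{|x|>R-1}\varphi^2\le1/10$. Call
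an interval \emph{of level $l$} if it has the form $\frac\nu82^l(j,j+1)$, $j\in\mathbb Z$, and
lies in $2^l[-R-2,R+2]$. A \emph{pattern} of depth $k\le\infty$ consists of an interval $I$ of
level $0$ and of intervals $I_l$ of level $l$, for some of the integers $0\le l<k$. We require
that for each finite $k'\le k$ at least half of the integers $l<k'$ occur.

\begin{lem}\label{l:pat}
There is $k<\infty$ such that for every pattern of depth $k$ we can write
$\varphi=\varphi_1+\varphi_2+\varphi_3$ with
\[
\varphi_1\in C_c^\infty(I),\qquad\widehat\varphi_2\in C_c^\infty\Big(\bigcup I_l\Big),\qquad
\|(1+x^2+D^2)\varphi_3\|\le\tfrac1{10}.
\]
\end{lem}

\begin{proof}
There are finitely many patterns of each finite depth. If the lemma fails, K\"onig's lemma
gives a pattern of infinite depth with no such decomposition. By the Hahn--Banach theorem
there is then a tempered distribution $f\ne0$ which vanishes on $I$, and whose Fourier
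transform vanishes on all the $I_l$. Put $f_1=(f*\psi_1)\psi_2$, where $\psi_1$ and
$\widehat\psi_2$ are smooth and supported close to $0$. This is a Schwartz function with the
same properties on slightly smaller intervals. Since $|I_l|\asymp2^l$ and
$I_l\subset[-C2^l,C2^l]$, Beurling's theorem applies to suitable subintervals of a subsequence,
after a reflection if necessary. So $f_1=0$. Letting $\psi_1\to\delta_0$ and $\psi_2\to1$ gives
$f=0$.
\end{proof}

Fix this $k$, and let $i\le n-k$. Let $G_i$ be the set of $x$ exposed at $i$. Let $G_i'$ be the
set of $\xi$ which, for every $k'\le k$, are exposed at no fewer than half of
$i,\dots,i+k'-1$. With $\{t\}=\min(1,t)$, put
\begin{align*}
V_i(x)&=\{2^i\dist(x,G_i)\}+C_4\{4\nu^{-1}2^i\dist(x,\RR\setminus H_i)\},\\
V_i'(\xi)&=\{2^{-i}\dist(\xi,G_i')\}
+C_4\sum_{i\le l<i+k}\{4\nu^{-1}2^{-l}\dist(\xi,\RR\setminus H_l')\}.
\end{align*}

\begin{lem}\label{l:one}
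If $C_4=C_4(\nu)$ is large enough, then $V_i(x)+V_i'(D)\ge\frac34$.
\end{lem}

\begin{proof}
By scaling we may take $i=0$. Write $V_0=e+C_4\kappa$ and $V_0'=e'+C_4\kappa'$. Let $\pi(z)$ be
the phase space translation by $z=(x_0,\xi_0)$, and let $\|f\|=1$. Recall that
\begin{equation}\label{moy}
\int|\langle f,\pi(z)\psi\rangle|^2\,\frac{dz}{2\pi}=\|f\|^2\|\psi\|^2 .
\end{equation}
For $\psi=\varphi$ the integrand is a probability density. Its marginals are the position and
frequency distributions of $f$, convolved with $\varphi^2$. Let $Z$ be the set where
$\dist(x_0,G_0)\le R$ and $\dist(\xi_0,G_0')\le R$. By the choice of $R$, the complement of $Z$
has mass at most $\langle(e(x)+e'(D))f,f\rangle+\frac15$.

For each $z\in Z$ there is a pattern such that $\kappa=1$ on $x_0+I$ and $\kappa'\ge1$ on every
$\xi_0+I_l$. With the corresponding decomposition of $\varphi$,
\begin{align*}
|\langle f,\pi(z)\varphi\rangle|\le{}&|\langle\kappa(x)f,\pi(z)\varphi_1\rangle|
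+|\langle\{\kappa'\}(D)f,\pi(z)\varphi_2\rangle|\\
&+\tfrac1{10}\|(1+x^2+D^2)^{-1}\pi(z)^*f\| .
\end{align*}
The functions $\varphi_1,\varphi_2$ come from a finite list, and $(1+x^2+D^2)^{-1}$ has
Hilbert--Schmidt norm less than one. By \eqref{moy}, the mass of $Z$ is therefore at most
$C_4\langle(\kappa(x)+\kappa'(D))f,f\rangle+\frac3{100}$. Add the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem A]
All constants depend only on $\nu$. The functions $V_i$ and $V_i'$ are bounded by $C$, and have
Lipschitz constants $C2^i$ and $C2^{-i}$. Convolving $V_i$ with a nonnegative band-limited
kernel gives $\widetilde V_i\ge0$, with spectrum in $[-C2^i,C2^i]$ and
$|\widetilde V_i-V_i|\le\frac1{20}$. Thus $\widetilde V_i(x)+V_i'(D)\ge0.7$.

Let $\xi\in Y$. Each $i$ with $\xi\notin G_i'$ starts an interval of integers on more than half
of which $\xi$ is not exposed. Choosing such intervals greedily from the left, we see that there
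are at most $0.02n$ such $i$. Hence, for small $\alpha_0$,
\begin{equation}\label{cost}
\sum_i\widetilde V_i(x)+\sum_iV_i'(\xi)\le0.1\,n,\qquad x\in X,\ \xi\in Y .
\end{equation}

Let $Q$ be a large integer and $\vartheta>0$ be small. For $1\le j\le j_0=\lfloor(n-k)/Q\rfloor$
put
\[
p_j=1-\vartheta\sum\widetilde V_i(x),\qquad q_j=\exp\Big(-\vartheta\sum V_i'(D)\Big),
\]
where the sums run over $(j-1)Q<i\le jQ$. Expanding in $\vartheta$ gives
\[
\|p_jq_j\|\le1-0.7\,\vartheta Q+C\vartheta^2Q^2 .
\]
The operators $B_j=p_1\cdots p_j\,q_1\cdots q_j$, $B_0=I$, satisfy
\[
B_j=(p_jq_j)\,(q_j^{-1}B_{j-1}q_j).
\]
Now $B_{j-1}$ moves frequencies by at most $C2^{(j-1)Q}$. Over that distance $\log q_j$ varies by
at most $C\vartheta$, with $C$ independent of $Q$. Decomposing according to the values of
$\log q_j$, we see that the entire function $\tau\mapsto q_j^{-\tau}B_{j-1}q_j^\tau$ has
exponential type at most $C\vartheta$. On the imaginary axis its norm is $\|B_{j-1}\|$. By the
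Phragm\'en--Lindel\"of theorem,
\[
\|q_j^{-1}B_{j-1}q_j\|\le e^{C\vartheta}\|B_{j-1}\| .
\]
Choosing first $Q$ and then $\vartheta$, we obtain $\|B_j\|\le e^{-\vartheta Qj/2}$ and
$1-p_j\le\frac12$. By \eqref{cost}, $\prod p_j(x)\prod q_j(\xi)\ge e^{-0.2\vartheta n}$ on
$X\times Y$. Therefore
\[
\|\one_X(x)\one_Y(D)\|\le e^{0.2\vartheta n}\|B_{j_0}\|\le Ce^{-0.3\vartheta n}.\qedhere
\]
\end{proof}

\end{document}
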